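\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Cut}{\mathsf{Cut}}
\DeclareMathOperator{\Val}{\mathsf{Val}}
\DeclareMathOperator{\Bal}{\mathsf{Bal}}
\DeclareMathOperator{\Imb}{\mathsf{Imb}}
\newcommand{\Comp}{\mathsf{Comp}}
\newcommand{\Sound}{\mathsf{Sound}}
\newcommand{\agw}{\alpha_{\mathrm{GW}}}
\newcommand{\trho}{\tilde{\rho}}
\newcommand{\mb}{\textsc{Max Bisection}}
\newcommand{\mc}{\textsc{Max Cut}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\obw}{\overline{\mathbf{w}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Balance Is a Burden:\\ Max Bisection Is Harder to Approximate than Max Cut}
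\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Austrin, Benabbas and Georgiou (SODA 2013) gave a $0.8776$-approximation
algorithm for \mb{}, and conjectured that the ratio can be brought arbitrarily
close to the Goemans--Williamson constant $\agw=0.8785672\ldots$. We show that,
under the Unique Games Conjecture (UGC), \mb{} is NP-hard to approximate within
$0.878567<\agw$. So under the hypotheses that make $\agw$ the threshold of
\mc{}, the conjecture is false: the bisection constraint makes the problem
strictly harder. The best previous hardness factor was $\agw+\epsilon$.

The separation holds for simple unweighted graphs, and it survives if the
algorithm may put anywhere between $49.9\%$ and $50.1\%$ of the vertices on each
side. The analysis comes down to an inequality in one variable and uses no
computer-assisted case analysis.
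\end{abstract}

\tableofcontents

\section{Introduction}

An instance of \mb{} is a graph with an even number of vertices. The task is to
split the vertices into two halves of the same size so that as many edges as
possible join the two halves.

If the sizes of the parts are unrestricted we get \mc{}. For that problem the
algorithm of Goemans and Williamson~\cite{GW95} has ratio
$\agw=0.8785672\ldots$, and under Khot's Unique Games Conjecture~\cite{Kho02}
any better constant is NP-hard to achieve~\cite{KKMO07,MOO10}. The hardness
passes to \mb{} by doubling the graph.

Algorithms have been slower to follow. Frieze and Jerrum~\cite{FJ97} obtained
the ratio $0.651$ for \mb{}, and a series of papers~\cite{Ye01,HZ02,FL06} raised
it to just over $0.70$. Raghavendra and Tan~\cite{RT12} reached $0.85$ using the
Lasserre hierarchy. Austrin, Benabbas and Georgiou~\cite{ABG16} then reached
$0.8776$, which to our knowledge is still the record. They conjectured a
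positive answer to the question that remained:
\begin{center}
\emph{Can \mb{} be approximated within $\agw-\epsilon$ for every $\epsilon>0$?}
\end{center}
Brakensiek, Huang, Potechin and Zwick~\cite{BHPZ25} recently gave evidence for a
negative answer. They showed that the uncorrelated SDP solutions rounded
in~\cite{RT12,ABG16} can have integrality gap $0.87853$. This limits one family
of algorithms, and they left open whether there is a matching separation in
computational hardness.

\subsection{Our Contributions}

We prove such a separation.

\begin{theorem}\label{thm:main}
Assuming the UGC, it is NP-hard to approximate \mb{} within a factor
$0.878567<\agw$, even on simple unweighted graphs.
\end{theorem}

Hence, assuming the UGC, the conjecture of~\cite{ABG16} is false unless
$\mathrm{P}=\mathrm{NP}$ (for randomized algorithms, unless
$\mathrm{NP}\subseteq\mathrm{BPP}$). A proof of the UGC has been announced in a
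recent preprint~\cite{Ope26}. Granting that result, our theorems are plain
NP-hardness statements. We do not rely on it, and keep the hypothesis explicit.

The margin below $\agw$ is small, but it does not come from insisting on exact
balance. For a set $S$ of vertices in an $n$-vertex graph, let
$\Imb(S)=\bigl||S|-|\overline S|\bigr|/n$.

\begin{theorem}\label{thm:robust}
Assume the UGC. There is a constant $c\approx0.8446$ such that, given a simple
unweighted graph, it is NP-hard to distinguish between the following cases.
\begin{description}
\item[Yes:] Some bisection cuts at least a fraction $c$ of the edges.
\item[No:] Every vertex set $S$ cuts at most a fraction
$\bigl(\agw-2.2\cdot10^{-7}+7\cdot10^{-5}\Imb(S)\bigr)c$ of the edges.
\end{description}
\end{theorem}

Since $\agw<0.87856721$, the case $\Imb(S)=0$ gives Theorem~\ref{thm:main}. For
sets with $0.499n\le|S|\le0.501n$ the factor is still at most
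$\agw-8\cdot10^{-8}$.

We do not give a better algorithm, and we do not determine the approximation
threshold of \mb{}. Together with~\cite{ABG16}, Theorem~\ref{thm:main} places it
between $0.8776$ and $0.878567$.

\subsection{Techniques and Comparison to Previous Work}

Without a global constraint, integrality gaps translate into Unique Games
hardness~\cite{Rag08,Aus10}. With one, the translation meets an obstacle. The
reduction runs one copy of a dictatorship test at each vertex of the unique
game, and a bisection only has to be balanced \emph{on average} over these
copies. A cheating solution can use the best unbalanced cut in half of the
copies and its complement in the other half. This is why the test obtained
in~\cite{BHPZ25}, which is sound against balanced functions, does not directly
give hardness. Ghoshal and Lee~\cite{GL23} obtain hardness from gaps under the
Small-Set Expansion Hypothesis, but with a loss in the ratio. Hardness below
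$\agw$ is known for \mc{} with unequal prescribed sides~\cite{AS19} and for
simultaneous \mc{}~\cite{BK20}. Neither result covers bisections.

We design a test for which balance on average is enough. The vertex weight sits
in two places: on long codes with a small bias $\mu>0$, and on one heavy
\emph{anchor} vertex which is shared by all copies of the test and which
dictators place on the negative side. The anchor has a single light edge. To cut
an $\agw$ fraction of this edge, the anchor must have average value at least
$2\agw-1\approx0.757$ in absolute value. Balance then forces the functions on
the long codes to have average bias at least $0.757\mu$. Complementing some of
the copies is now of no use. Random hyperplane rounding, which is what achieves
$\agw$ on the other edges, produces an absolute bias of only about $0.64\mu$ on
average.

It remains to make the other edges penalize any strategy that produces much more
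bias than hyperplane rounding does. Functions without influential coordinates
behave like threshold roundings. Write the threshold used at bias $\mu$ as
$\tau g$, where $\tau=\mu/\sqrt{1-\mu^2}$ and $g$ may vary from copy to copy.
Hyperplane rounding corresponds to a standard normal $g$, whereas the anchor
asks for $\E|g|>0.93$. A loop at bias $\mu$ imposes roughly $\E g^2\le1$, which
still permits $g=\pm1$. We therefore use three closed walks, of lengths $1$, $2$
and $3$, each tracing a great circle in steps of the critical angle of \mc{}.
Their values are bounded by explicit functions of $g$ alone, and a suitable
combination of them acts like a constraint on the second, fourth and sixth
moments of $g$. This rules out $\E|g|>0.93$.

Several ingredients come from earlier work. The reduction follows Khot et
al.~\cite{KKMO07}, with long codes of several biases and negatively correlated
configurations as in Austrin~\cite{Aus10}. Our templates are a variant of the
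blueprints of~\cite{BHPZ25}. That paper also uses biases of zero vertex weight,
and exploits the fact that balance pushes thresholds away from those of
hyperplane rounding. The loop and the anchor edge are close to the two worst
configurations for linear rounding found in~\cite{ABG16}. Comparing a walk along
a circle with its endpoints is in the spirit of Kindler and
O'Donnell~\cite{KO12}. What is new is the use of a shared anchor to get past the
averaging obstacle, and the three-walk test that makes the anchor effective.

\subsection{Organization}

Section~\ref{sec:prelims} fixes notation and recalls the tools we need.
Section~\ref{sec:family} gives a general reduction, parameterized by a small
weighted graph. Section~\ref{sec:walks} chooses this graph and proves
Theorem~\ref{thm:robust}, up to a one-variable inequality that is proved in
Section~\ref{sec:ineq}. Section~\ref{sec:conclusion} lists some open questions.

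\section{Preliminaries}\label{sec:prelims}

Throughout, $\theta=2.33112237\ldots$ is the critical angle of \mc{}, that is,
the solution of $\tan(\theta/2)=\theta$ in $(\pi/2,\pi)$. We put
$\sigma=-\cos\theta=0.68915773\ldots$, so that
\begin{equation}\label{eq:gw}
\agw\cdot\frac{1+\sigma}{2}=\frac{\theta}{\pi}.
\end{equation}

\subsection{Configurations}

A \emph{configuration} $(\mu_1,\mu_2,\rho)$ describes a pair of bits
$x,x'\in\{-1,1\}$ with $\E x=\mu_1$, $\E x'=\mu_2$ and $\E xx'=\rho$. The pair
$(x,x')$ has probability $(1+\mu_1x+\mu_2x'+\rho xx')/4$, and the correlation
coefficient of the two bits is
\[
\trho=\frac{\rho-\mu_1\mu_2}{\sqrt{(1-\mu_1^2)(1-\mu_2^2)}}.
\]

\begin{definition}
A configuration is \emph{admissible} if
$-1+|\mu_1+\mu_2|<\rho<1-|\mu_1-\mu_2|$ and $\rho\le\mu_1\mu_2$.
\end{definition}

In an admissible configuration all four probabilities are positive and
$-1<\trho\le0$.

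\subsection{Normal Distributions}

Let $\Phi$ be the standard normal distribution function, and let
$r(t)=2\Phi(t)-1$. This is the mean of a bit that equals $1$ when a standard
normal variable is at most $t$, and $-1$ otherwise. For
$t,t'\in[-\infty,\infty]$ define
\[
\Cut_{\trho}(t,t')=\Pr[\text{exactly one of $X\le t$ and $X'\le t'$ holds}],
\]
where $X,X'$ are jointly normal with mean $0$, variance $1$ and correlation
$\trho$. The following formula is classical~\cite{Owe56}. A proof is in
Appendix~\ref{app}.

\begin{lemma}\label{lem:owen}
Let $\trho\in(-1,1)$ and $k=\sqrt{(1-\trho)/(1+\trho)}$. Then
\[
\Cut_{\trho}(t,t)=\frac2\pi\int_0^k\frac{e^{-t^2(1+x^2)/2}}{1+x^2}\,dx.
\]
\end{lemma}

\subsection{Unique Games and Influences}

A \emph{unique game} is a bipartite multigraph $(U,V,E)$ with a permutation
$\pi_e$ of $[L]$ on each edge. A labeling $\ell:U\cup V\to[L]$ satisfies
$e=(u,v)$ if $\pi_e(\ell(u))=\ell(v)$. The value of the game is the largest
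fraction of edges satisfied by a labeling. The UGC states that for every
$\eta>0$ there is an $L$ for which it is NP-hard to distinguish value at least
$1-\eta$ from value at most $\eta$.

Give $\{-1,1\}^L$ the product measure in which every coordinate has mean $\mu$.
A function $f$ on this space has Fourier coefficients $\hat f(S)$ in the
orthonormal basis $\prod_{i\in S}\bigl((x_i-\mu)/\sqrt{1-\mu^2}\bigr)$. Its
low-degree influences are
\[
\Inf_i^{\le d}(f)=\sum_{S\ni i,\ |S|\le d}\hat f(S)^2.
\]
They are convex in $f$. If $|f|\le1$, each is at most $1$ and their sum is at
most $d$.

\begin{theorem}[Mossel {\cite[Theorem 1.14]{Mos10}}]\label{thm:mossel}
For every admissible configuration and every $\zeta>0$ there are $d$ and
$\delta>0$ such that the following holds for all $L$. Draw the pairs
$(x_i,x_i')$, $i\in[L]$, independently from the configuration. Let
$f,f':\{-1,1\}^L\to[-1,1]$ satisfy $\E f(x)=r(t)$, $\E f'(x')=r(t')$ and
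$\Inf_i^{\le d}(f),\Inf_i^{\le d}(f')\le\delta$ for all $i$. Then
\[
\E\,\frac{1-f(x)f'(x')}{2}\le\Cut_{\trho}(t,t')+\zeta.
\]
\end{theorem}

The statement in~\cite{Mos10} concerns $[0,1]$-valued functions and ordinary
influences. Appendix~\ref{app} gives the routine translation.

\section{A Family of Bisection Instances}\label{sec:family}

Our reduction takes the following object as a parameter.

\begin{definition}\label{def:template}
A \emph{template} consists of:
\begin{enumerate}
\item a finite set $T$ of \emph{types}, with biases $\mu_a\in(-1,1)$ for
$a\in T$;
\item a \emph{root} $o\in T$, whose bias $\mu=\mu_o$ is positive;
\item a finite list of edges $ab$ between types (loops and parallel edges are
allowed), with weights $\omega_{ab}>0$ of total $\Omega$, such that each
configuration $(\mu_a,\mu_b,-\sigma)$ is admissible;
\item an \emph{anchor weight} $\lambda>0$.
\end{enumerate}
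Writing $\trho_{ab}$ for the correlation coefficient of
$(\mu_a,\mu_b,-\sigma)$, we set
\begin{align*}
\Comp&=\Omega\,\frac{1+\sigma}{2}+\lambda,\\
\Sound&=\sup_{t\in[-\infty,\infty]^T}\left[\sum_{ab}\omega_{ab}
\Cut_{\trho_{ab}}(t_a,t_b)+\frac\lambda2\left(1+\frac{|r(t_o)|}{\mu}\right)\right].
\end{align*}
\end{definition}

The supremum is over all thresholds, with no balance condition. This is what
allows us to average over the vertices of a unique game.

\begin{theorem}\label{thm:reduction}
Assume the UGC, and fix a template and $\zeta>0$. Given a simple unweighted
graph, it is NP-hard to distinguish between the following cases.
\begin{description}
\item[Yes:] Some bisection cuts at least a fraction
$\Comp/(\Omega+\lambda)-\zeta$ of the edges.
\item[No:] The fraction of edges cut by any vertex set $S$ is at most
\[
\frac{1}{\Omega+\lambda}\left(\Sound+\frac{\lambda(1+\mu)}{2\mu}\Imb(S)\right)+\zeta.
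\]
\end{description}
\end{theorem}

Given a unique game, we first build a graph with weights on both vertices and
edges. A random vertex of $U$ or of $V$ always means the corresponding endpoint
of a uniformly random edge. For $x\in\{-1,1\}^L$ and a permutation $\pi$, the
string $\pi x$ is defined by $(\pi x)_{\pi(i)}=x_i$.

\paragraph{Vertices.}
The vertex set is $Z=\{z_+,z_-\}\cup(V\times T\times\{-1,1\}^L)$. The anchor
$z_-$ has weight $m(z_-)=\mu$. The weight $m(v,o,x)$ is the probability of $v$
times the probability of $x$ under the product measure of bias $\mu$. All other
vertices have weight zero. The total vertex weight is $1+\mu$.

\paragraph{Edges.}
There is an edge $z_+z_-$ of weight $\lambda$. For each template edge $ab$, a
total weight of $\omega_{ab}$ is distributed according to the following
experiment.
\begin{enumerate}
\item Pick a random $u\in U$, and two independent uniformly random edges
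$e=(u,v)$ and $e'=(u,v')$ at $u$.
\item Draw the pairs $(x_i,x_i')$, $i\in[L]$, independently from
$(\mu_a,\mu_b,-\sigma)$.
\item Join $(v,a,\pi_ex)$ to $(v',b,\pi_{e'}x')$.
\end{enumerate}
Denote the resulting edge weights by $w(z,z')$. Their total is $\Omega+\lambda$.

Each vertex will later be replaced by many copies, so we must allow fractional
assignments $f:Z\to[-1,1]$. For these we define
\[
\Val(f)=\sum_{zz'}w(z,z')\,\frac{1-f(z)f(z')}{2},\qquad
\Bal(f)=\sum_zm(z)f(z).
\]

\subsection{Overview of Analysis}

The analysis has three parts.

\begin{lemma}\label{lem:comp}
If the game has value at least $1-\eta$, then some $f:Z\to\{-1,1\}$ has
$\Bal(f)=0$ and $\Val(f)\ge\Comp-2\eta\Omega$.
\end{lemma}

\begin{lemma}\label{lem:sound}
For every $\zeta>0$ there is an $\eta>0$, independent of $L$, such that if the
game has value at most $\eta$, then every $f:Z\to[-1,1]$ satisfies
\[
\Val(f)\le\Sound+\frac{\lambda}{2\mu}|\Bal(f)|+2\zeta\Omega.
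\]
\end{lemma}

\begin{lemma}\label{lem:weights}
Fix $L$ and $\zeta>0$. One can construct in polynomial time a simple unweighted
graph $G$ with the following properties.
\begin{enumerate}
\item If $f:Z\to\{-1,1\}$ has $\Bal(f)=0$, then some bisection of $G$ cuts at
least a fraction $\Val(f)/(\Omega+\lambda)-\zeta$ of the edges.
\item For every vertex set $S$ of $G$ there is an $f:Z\to[-1,1]$ with
$|\Bal(f)|\le(1+\mu)(\Imb(S)+\zeta)$, such that $S$ cuts at most a fraction
$\Val(f)/(\Omega+\lambda)+\zeta$ of the edges.
\end{enumerate}
\end{lemma}

Theorem~\ref{thm:reduction} follows by applying the three lemmata with
sufficiently small $\zeta$ and $\eta$.

\subsection{Analysis of Completeness}

\begin{proof}[Proof of Lemma~\ref{lem:comp}]
Let $\ell$ be an optimal labeling. Set $f(z_\pm)=\pm1$ and
$f(v,a,x)=x_{\ell(v)}$. The root type contributes $\mu$ to $\Bal(f)$ and the
anchor contributes $-\mu$, so $\Bal(f)=0$. The edge $z_+z_-$ is cut. In the
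experiment, $e$ and $e'$ are both satisfied with probability at least $1-2\eta$.
In that case the two endpoints receive the values $x_{\ell(u)}$ and
$x'_{\ell(u)}$, which differ with probability $(1+\sigma)/2$.
\end{proof}

\subsection{Analysis of Soundness}

\begin{proof}[Proof of Lemma~\ref{lem:sound}]
Choose $d$ and $\delta$ so that Theorem~\ref{thm:mossel} holds with error
$\zeta$ for every edge of the template. Define
\[
f_{v,a}(x)=f(v,a,x),\qquad F_{u,a}(x)=\E_{e=(u,v)}f_{v,a}(\pi_ex),
\]
where $e$ is a random edge at $u$. We view both as functions on the cube of bias
$\mu_a$. Let $t_{u,a}\in[-\infty,\infty]$ be given by
$r(t_{u,a})=\E_xF_{u,a}(x)$. Since $e$ and $e'$ are independent given $u$,
\begin{equation}\label{eq:val}
\Val(f)=\lambda\,\frac{1-f(z_+)f(z_-)}{2}
+\E_u\sum_{ab}\omega_{ab}\E_{x,x'}\frac{1-F_{u,a}(x)F_{u,b}(x')}{2}.
\end{equation}

We begin with the first term. We have $\Bal(f)=\mu f(z_-)+\E_ur(t_{u,o})$, and
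therefore
\begin{equation}\label{eq:anchor}
\frac{1-f(z_+)f(z_-)}{2}\le\frac{1+|f(z_-)|}{2}
\le\E_u\frac12\left(1+\frac{|r(t_{u,o})|}{\mu}\right)+\frac{|\Bal(f)|}{2\mu}.
\end{equation}

For the second term, call $u$ \emph{influential} if
$\Inf_i^{\le d}(F_{u,a})>\delta$ for some $a$ and $i$. Let $\nu$ be the
probability that a random $u$ is influential. Label each influential $u$ by such
an $i$. For $v\in V$, list the coordinates $i'$ with
$\Inf_{i'}^{\le d}(f_{v,a})\ge\delta/2$ for some $a$. The list has at most
$2|T|d/\delta$ entries. Label $v$ by a random entry, or arbitrarily if the list
is empty.

If $u$ is influential by way of $a$ and $i$, convexity gives
\[
\delta<\E_{e=(u,v)}\Inf^{\le d}_{\pi_e(i)}(f_{v,a}).
\]
So $\pi_e(i)$ is on the list of $v$ for at least a fraction $\delta/2$ of the
edges at $u$. In expectation the labeling thus satisfies at least a fraction
$\nu\delta^2/(4|T|d)$ of the edges. Taking $\eta\le\zeta\delta^2/(4|T|d)$, we
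conclude that $\nu\le\zeta$.

An influential $u$ contributes at most $\Omega$ to the sum in~\eqref{eq:val}. To
every other $u$ we apply Theorem~\ref{thm:mossel}. Together
with~\eqref{eq:anchor} this gives
\[
\Val(f)\le\E_u\left[\sum_{ab}\omega_{ab}\Cut_{\trho_{ab}}(t_{u,a},t_{u,b})
+\frac\lambda2\left(1+\frac{|r(t_{u,o})|}{\mu}\right)\right]
+\frac{\lambda}{2\mu}|\Bal(f)|+2\zeta\Omega.
\]
For every $u$ the expression in brackets is at most $\Sound$.
\end{proof}

\subsection{Removing the Weights}

We use the standard method of replacing vertices by clouds and edges by
expanders (see~\cite{CST01,BHPZ25}).

\begin{proof}[Proof of Lemma~\ref{lem:weights}]
In this proof we rescale $m$ and $w$ to have total $1$, and rescale $\Bal$ and
$\Val$ with them. Let $\gamma>0$ be a small constant. The weights are
nonnegative rational combinations of finitely many fixed positive reals. We
approximate these by rationals within a factor $1\pm\gamma$, which changes
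$\Val$ and $\Bal$ by $O(\gamma)$.

Let $K=\lceil|Z|/\gamma\rceil$, and replace each $z\in Z$ by
$n_z=\lceil K^2m(z)\rceil+K$ \emph{blocks}. Let $N=\sum_zn_z$. Then
$\sum_z|n_z/N-m(z)|=O(\gamma)$. Spread the weight of each edge $zz'$ evenly over
the $n_zn_{z'}$ corresponding pairs of blocks. Pairs consisting of the same
block twice receive total weight at most $1/K\le\gamma$, and we discard them.

Take a prime $p\ge N^2/\gamma^2$ of polynomial size, and make each block a copy
of $\mathbb F_p^2$. For two distinct blocks joined by weight $w'$, choose a set
$D\subseteq\mathbb F_p$ of size $\lfloor pw'\rfloor$. Join $(x,y)$ in the first
block to $(x',y')$ in the second if $y+y'-xx'\in D$. This gives
$p^3\lfloor pw'\rfloor$ edges. So the fractions of edges between the various
pairs of blocks agree with the weights, up to a total error of $O(\gamma)$.

For a single element of $D$, the bipartite graph just defined is $p$-regular.
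Two distinct vertices on one side have one common neighbor if their first
coordinates differ, and none otherwise. Hence its second singular value is
$\sqrt p$. It follows that a $\pm1$ assignment with means $s$ and $s'$ on the
two blocks cuts a fraction $(1-ss')/2\pm p^{-1/2}$ of the edges between them.

Finally, add a fraction $\Theta(\gamma)$ of isolated vertices, making the total
number of vertices even. This is the graph $G$.

Given a $\pm1$ assignment to $G$, let $f(z)$ be its mean over the blocks of $z$.
By bilinearity, the fraction of edges cut is $\Val(f)\pm O(\gamma)$. The mean of
the assignment over all of $G$ is $\Bal(f)\pm O(\gamma)$. This proves the second
item for small $\gamma$. For the first, give every vertex in the blocks of $z$
the value $f(z)$. The resulting imbalance is $O(\gamma)$. If the constant in
$\Theta(\gamma)$ is large enough, the isolated vertices can be assigned so as to
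cancel it exactly.
\end{proof}

\section{Three Closed Walks: A Hardness Factor of 0.878567}\label{sec:walks}

We now choose the template. Let
\[
\mu=\sqrt{3/128}=0.15309\ldots,\qquad
\tau=\frac{\mu}{\sqrt{1-\mu^2}}=\sqrt{0.024}.
\]
There are four types. The edges form three closed walks from the root to itself,
of lengths $j=1,2,3$, which share only the root. The biases along the walks are
\begin{align*}
j=1:&\quad\mu,\ \ \mu;\\
j=2:&\quad\mu,\ \ -\frac\mu\sigma,\ \ \mu;\\
j=3:&\quad\mu,\ \ -\frac{\mu}{1+2\sigma},\ \ -\frac{\mu}{1+2\sigma},\ \ \mu.
\end{align*}
On every edge $ab$ we have $|\mu_a+\mu_b|\le2\mu<0.307<1-\sigma$. All biases are
less than $1/4$ in absolute value, so also $|\mu_a-\mu_b|<1+\sigma$ and
$\mu_a\mu_b>-\sigma$. Thus all the configurations are admissible.

\subsection{Analysis of a Single Walk}

For $j=1,2,3$ define
\[
\kappa_j=\frac{1-\cos j\theta}{1+\cos j\theta-2\mu^2},\qquad
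\Delta_j(t)=\frac2\pi\int_0^{\sqrt{\kappa_j}}\frac{e^{-t^2(1+x^2)/2}}{1+x^2}\,dx,
\]
and put
\[
W_1=\Delta_1,\qquad W_2=2-\Delta_2,\qquad W_3=2+\Delta_3.
\]
The next lemma eliminates all thresholds except that of the root. Its second
item says that nothing is lost when the thresholds come from a random
hyperplane.

\begin{lemma}\label{lem:walk}
Let $j\in\{1,2,3\}$.
\begin{enumerate}
\item For any thresholds $(t_a)_{a\in T}$, the sum of
$\Cut_{\trho_{ab}}(t_a,t_b)$ over the $j$ edges of walk $j$ is at most
$W_j(t_o)$.
\item If $g$ is standard normal, then $\E W_j(\tau g)=j\theta/\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\be_0,\be_1,\be_2$ be an orthonormal basis of $\mathbb R^3$, and let
$h=\mu/\cos(j\theta/2)$. In all three cases $|h|<0.4$. For $i=0,\dots,j$ define
the unit vector
\[
\bv_i=\cos\varphi_i\,\bigl(h\be_0+\sqrt{1-h^2}\,\be_1\bigr)+\sin\varphi_i\,\be_2,
\qquad\varphi_i=(i-j/2)\theta.
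\]
Then $\ip{\bv_i}{\bv_{i'}}=\cos((i-i')\theta)$, so consecutive vectors have
inner product $-\sigma$. Moreover, $\ip{\bv_i}{\be_0}=h\cos\varphi_i$ is the
bias at position $i$ of the walk. For $j=3$ this uses
$\cos(3\theta/2)/\cos(\theta/2)=2\cos\theta-1$.

Let $\obw_i$ be the normalized projection of $\bv_i$ onto $\be_0^\perp$, and let
$\bg$ be a standard Gaussian vector in $\be_0^\perp$. Set $x_i=1$ if
$\ip{\obw_i}{\bg}$ is at most the threshold of the type at position $i$, and
$x_i=-1$ otherwise. The inner product $\ip{\obw_i}{\obw_{i+1}}$ is the
correlation coefficient of the corresponding edge. So the sum in the first item
is the expected number of sign changes in $x_0,\dots,x_j$.

The number of sign changes is at most $j$, and it is odd exactly when
$x_0\ne x_j$. Let $I$ be the indicator of this event. For $j=1,2,3$, the number
of sign changes is therefore at most $I$, $2-I$ and $2+I$ respectively. Both
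$x_0$ and $x_j$ use the threshold $t_o$, and
\[
\ip{\obw_0}{\obw_j}=\frac{\cos j\theta-\mu^2}{1-\mu^2}.
\]
Lemma~\ref{lem:owen} gives $\E I=\Delta_j(t_o)$, which proves the first item.

Now let $t_o=\tau g$, with $g$ independent of $\bg$. Then $x_0$ and $x_j$ are
the signs of the inner products of $\bv_0$ and $\bv_j$ with $g\be_0-\bg$, which
is a standard Gaussian vector in $\mathbb R^3$. Hence $\pi\E\Delta_j(\tau g)$ is
the angle between $\bv_0$ and $\bv_j$. For $j=1,2,3$ this angle is $\theta$,
$2\pi-2\theta$ and $3\theta-2\pi$ respectively, and the second item follows.
\end{proof}

\subsection{Choosing the Weights}

The three walks are meant to cancel almost completely. We therefore specify
their weights by a linear system, which makes the cancellation exact where it
matters. Let $B_1,B_2,B_3$ be the solution of
\begin{equation}\label{eq:system}
\begin{aligned}
B_1-B_2+B_3&=0.00288,\\
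B_1\kappa_1-B_2\kappa_2+B_3\kappa_3&=0.17136,\\
B_1\kappa_1^2-B_2\kappa_2^2+B_3\kappa_3^2&=4.4144.
\end{aligned}
\end{equation}
Every edge of walk $j$ gets the weight $A_j=B_j/\sqrt{\kappa_j}$. To within
$10^{-5}$, the values are as follows.
\begin{center}
\begin{tabular}{c|ccc}
$j$&$\kappa_j$&$B_j$&$A_j$\\\hline
$1$&$6.39912$&$0.12791$&$0.05057$\\
$2$&$1.16292$&$0.61617$&$0.57138$\\
$3$&$0.14127$&$0.49113$&$1.30671$
\end{tabular}
\end{center}
In particular the weights are positive, and
$\Omega=A_1+2A_2+3A_3=5.1134\ldots$. Finally, let
\[
\beta=\frac{0.012^3}{6}=2.88\cdot10^{-7},\qquad
\lambda=340\,\beta\sqrt{\frac2\pi}\,\frac\mu\tau=7.720\ldots\cdot10^{-5}.
\]
This completes the template. Note that $4.31<\Comp<4.32$.

To analyze it, define
\begin{equation}\label{eq:Q}
Q(\xi)=\sum_{j=1}^3(-1)^{j+1}B_j\int_0^1
\frac{1-e^{-\xi(1+\kappa_jx^2)}}{1+\kappa_jx^2}\,dx
\end{equation}
and
\[
q(g)=\frac{Q(0.012g^2)}{\beta},\qquad Y(g)=\int_0^ge^{-0.012s^2}\,ds.
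\]

\begin{lemma}\label{lem:ineq}
The function $q$ has the following properties.
\begin{enumerate}
\item If $g$ is standard normal, then $\E q(g)\le88.1$.
\item For every $g\in[0,\infty]$ we have $q(g)\ge170\,Y(g)-66$.
\end{enumerate}
\end{lemma}

We prove the lemma in Section~\ref{sec:ineq}. First we use it to finish the
proof of our main result.

\begin{proof}[Proof of Theorem~\ref{thm:robust}]
Recall that $\tau^2/2=0.012$. Rescaling the variable of integration in
$\Delta_j$ by $\sqrt{\kappa_j}$ shows that
$\sum_jA_jW_j(\tau g)+\frac{2\beta}{\pi}q(g)$ does not depend on $g$. We bound
this constant by averaging over a standard normal $g$. By the second item of
Lemma~\ref{lem:walk} and the first item of Lemma~\ref{lem:ineq}, for every $g$,
\[
\sum_jA_jW_j(\tau g)\le\Omega\,\frac\theta\pi+\frac{2\beta}{\pi}\bigl(88.1-q(g)\bigr).
\]

Now take arbitrary thresholds and write $|t_o|=\tau g$. Then
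$|r(t_o)|=\sqrt{2/\pi}\,\tau Y(g)$, so by the choice of $\lambda$,
\[
\frac{\lambda|r(t_o)|}{2\mu}=\frac{2\beta}{\pi}\cdot170\,Y(g).
\]
The functions $W_j$ are even. The first item of Lemma~\ref{lem:walk} and the
second item of Lemma~\ref{lem:ineq} therefore give
\[
\Sound\le\Omega\,\frac\theta\pi+\frac\lambda2
+\frac{2\beta}{\pi}\sup_{g\ge0}\bigl(88.1-q(g)+170\,Y(g)\bigr)
\le\Omega\,\frac\theta\pi+\frac\lambda2+154.1\cdot\frac{2\beta}{\pi}.
\]
By~\eqref{eq:gw} we have $\agw\Comp=\Omega\theta/\pi+\agw\lambda$. Hence
\[
\agw\Comp-\Sound\ge\Bigl(\agw-\frac12\Bigr)\lambda-154.1\cdot\frac{2\beta}{\pi}
>(2.9224-2.8254)\cdot10^{-5}=9.7\cdot10^{-7}.
\]
Using $4.31<\Comp<4.32$, we obtain
\[
\frac{\Sound}{\Comp}<\agw-2.24\cdot10^{-7},\qquad
\frac{\lambda(1+\mu)}{2\mu\,\Comp}<6.8\cdot10^{-5}.
\]
The theorem now follows from Theorem~\ref{thm:reduction}, with $\zeta$
sufficiently small and $c=\Comp/(\Omega+\lambda)-\zeta$.
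\end{proof}

\section{Proof of the One-Variable Inequality}\label{sec:ineq}

\begin{proof}[Proof of Lemma~\ref{lem:ineq}]
We have $Q(0)=0$. Differentiating~\eqref{eq:Q} gives, for $n\ge0$,
\begin{equation}\label{eq:deriv}
Q^{(n+1)}(\xi)=(-1)^n\sum_{j=1}^3(-1)^{j+1}B_j
\int_0^1(1+\kappa_jx^2)^ne^{-\xi(1+\kappa_jx^2)}\,dx.
\end{equation}
The system~\eqref{eq:system} determines the first three derivatives at zero
exactly:
\begin{align*}
Q'(0)&=0.00288,\\
-Q''(0)&=0.00288+\tfrac13\cdot0.17136=0.06,\\
Q'''(0)&=0.00288+\tfrac23\cdot0.17136+\tfrac15\cdot4.4144=1.
\end{align*}
For the next two derivatives rough values suffice. Let
\[
I_n(\kappa)=\int_0^1(1+\kappa x^2)^n\,dx=\sum_{i=0}^n\binom ni\frac{\kappa^i}{2i+1}.
\]
To within $0.01$ we have the following values.
\begin{center}
\begin{tabular}{c|ccc}
&$j=1$&$j=2$&$j=3$\\\hline
$B_jI_3(\kappa_j)$&$8.877$&$1.971$&$0.567$\\
$B_jI_4(\kappa_j)$&$50.490$&$3.250$&$0.596$
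\end{tabular}
\end{center}
The first row is in fact accurate to within $0.001$, and gives
$7.4<-Q^{(4)}(0)<7.5$. For the fifth derivative we drop terms of the favorable
sign in~\eqref{eq:deriv} and use $1+\kappa_1<7.4$. The second row then gives
\begin{equation}\label{eq:fifth}
50e^{-7.4\xi}-3.3\le Q^{(5)}(\xi)\le52\qquad\text{for all }\xi\ge0.
\end{equation}

\paragraph{The expectation.}
By Taylor's theorem and the upper bound in~\eqref{eq:fifth}, for all real $g$,
\[
q(g)\le120g^2-15g^4+g^6-0.003\cdot7.4\,g^8+7.2\cdot10^{-6}\cdot52\,g^{10}.
\]
The moments $\E g^2,\E g^4,\dots,\E g^{10}$ of a standard normal variable are
$1,3,15,105,945$. Hence
\[
\E q(g)\le120-45+15-2.331+0.354<88.1.
\]

\paragraph{The pointwise bound for $0\le g\le4$.}
Here $\xi=0.012g^2\le0.192$, and on this range $Q^{(5)}\ge0$
by~\eqref{eq:fifth}. Taylor's theorem, applied to $Q$ and to $Q'$, gives
\begin{equation}\label{eq:poly}
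q(g)\ge q_0(g)\quad\text{and}\quad q'(g)\ge q_0'(g),\qquad\text{where }
q_0(g)=120g^2-15g^4+g^6-0.0225g^8.
\end{equation}
As $Y(g)\le g$, it is enough to show that $q_0(g)-170g+66\ge0$ on $[0,4]$.
Polynomial division gives the exact identity
\[
q_0(g)-170g+66=(g^2-3.9g+2.6)^2R_1(g)+R_2(g),
\]
where
\begin{align*}
R_1(g)&=9.62490875+3.83019g+0.090325g^2-0.1755g^3-0.0225g^4,\\
R_2(g)&=0.93561685-0.69893495g+0.6212686125g^2-0.08171865g^3.
\end{align*}
On $[0,4]$ we have $g^3\le16g$ and $g^4\le64g$, so $R_1(g)\ge9.6-0.42g>0$. Also
$g^3\le4g^2$, so $R_2(g)\ge0.93-0.7g+0.29g^2$. This quadratic has negative
discriminant and is therefore positive.

\paragraph{The pointwise bound for $g\ge4$.}
The bound holds at $g=4$, so it suffices to prove that $q'(g)\ge170\,Y'(g)$ for
$g\ge4$. The case $g=\infty$ then follows by taking limits. Let
\[
P(\xi)=B_1e^{-\kappa_1\xi}-B_2e^{-\kappa_2\xi}+B_3e^{-\kappa_3\xi}.
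\]
By~\eqref{eq:deriv} with $n=0$ and the substitution $s=gx$,
\begin{equation}\label{eq:ratio}
\frac{q'(g)}{Y'(g)}=\frac{0.024}{\beta}\int_0^gP(0.012s^2)\,ds.
\end{equation}
The function
\[
e^{\kappa_2\xi}P(\xi)=B_1e^{-(\kappa_1-\kappa_2)\xi}-B_2+B_3e^{(\kappa_2-\kappa_3)\xi}
\]
is convex. Its value at $0$ is $0.00288$, and its value at $0.192$ exceeds
$0.046-0.617+0.597=0.026$. It is therefore increasing and positive on
$[0.192,\infty)$. So the ratio~\eqref{eq:ratio} is increasing for $g\ge4$. At
$g=4$ the ratio is at least $q_0'(4)=314.88>170$, by~\eqref{eq:poly} and because
$0<Y'\le1$. This completes the proof.
\end{proof}

\section{Conclusion and Future Work}\label{sec:conclusion}

We have shown that, under the UGC, \mb{} is NP-hard to approximate within a
factor strictly smaller than $\agw$. This contrasts with \textsc{Max 2-Sat},
whose threshold is unchanged by a bisection constraint~\cite{ABG16}.

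The main open problem is to locate the threshold in the interval
$[0.8776,0.878567]$. We chose our template so that its soundness depends on one
variable only. Theorem~\ref{thm:reduction} applies to any template, and a
computer search over larger ones may give a better constant. We do not know
whether the value $0.87853$ of~\cite{BHPZ25} can be reached in this way, since
their test is analyzed under exact balance and the reduction provides balance
only on average.

Our instances are far from regular. The anchor accounts for about $13\%$ of the
vertices and almost none of the edges, while three of the types carry many edges
and almost no vertices. It would be interesting to know whether the ratio
$\agw-\epsilon$ can be achieved on regular graphs.

\begin{thebibliography}{KKMO07}

\bibitem[ABG16]{ABG16}
P.~Austrin, S.~Benabbas and K.~Georgiou.
Better balance by being biased: A 0.8776-approximation for Max Bisection.
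\emph{ACM Trans. Algorithms}, 13(1), 2016. Preliminary version in SODA 2013.
arXiv:1205.0458.

\bibitem[AS19]{AS19}
P.~Austrin and A.~Stankovi\'c.
Global cardinality constraints make approximating some Max-2-CSPs harder.
In \emph{APPROX/RANDOM}, 2019. arXiv:1907.04165.

\bibitem[Aus10]{Aus10}
P.~Austrin.
Towards sharp inapproximability for any 2-CSP.
\emph{SIAM J. Comput.}, 39(6), 2010.

\bibitem[BHPZ25]{BHPZ25}
J.~Brakensiek, N.~Huang, A.~Potechin and U.~Zwick.
MAX BISECTION might be harder to approximate than MAX CUT.
arXiv:2512.04951, 2025.

\bibitem[BK20]{BK20}
A.~Bhangale and S.~Khot.
Simultaneous Max-Cut is harder to approximate than Max-Cut.
In \emph{CCC}, 2020.

\bibitem[CST01]{CST01}
P.~Crescenzi, R.~Silvestri and L.~Trevisan.
On weighted vs unweighted versions of combinatorial optimization problems.
\emph{Inform. and Comput.}, 167(1), 2001.

\bibitem[FJ97]{FJ97}
A.~Frieze and M.~Jerrum.
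Improved approximation algorithms for MAX $k$-CUT and MAX BISECTION.
\emph{Algorithmica}, 18(1), 1997.

\bibitem[FL06]{FL06}
U.~Feige and M.~Langberg.
The RPR$^2$ rounding technique for semidefinite programs.
\emph{J. Algorithms}, 60(1), 2006.

\bibitem[GL23]{GL23}
S.~Ghoshal and E.~Lee.
On lifting integrality gaps to SSEH hardness for globally constrained CSPs.
In \emph{FOCS}, 2023. arXiv:2308.09667.

\bibitem[GW95]{GW95}
M.~X. Goemans and D.~P. Williamson.
Improved approximation algorithms for maximum cut and satisfiability problems
using semidefinite programming.
\emph{J. ACM}, 42(6), 1995.

\bibitem[HZ02]{HZ02}
E.~Halperin and U.~Zwick.
A unified framework for obtaining improved approximation algorithms for maximum
graph bisection problems.
\emph{Random Structures Algorithms}, 20(3), 2002.

\bibitem[Kho02]{Kho02}
S.~Khot.
On the power of unique 2-prover 1-round games.
In \emph{STOC}, 2002.

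\bibitem[KKMO07]{KKMO07}
S.~Khot, G.~Kindler, E.~Mossel and R.~O'Donnell.
Optimal inapproximability results for MAX-CUT and other 2-variable CSPs?
\emph{SIAM J. Comput.}, 37(1), 2007.

\bibitem[KO12]{KO12}
G.~Kindler and R.~O'Donnell.
Gaussian noise sensitivity and Fourier tails.
In \emph{CCC}, 2012.

\bibitem[MOO10]{MOO10}
E.~Mossel, R.~O'Donnell and K.~Oleszkiewicz.
Noise stability of functions with low influences: invariance and optimality.
\emph{Ann. of Math.}, 171(1), 2010.

\bibitem[Mos10]{Mos10}
E.~Mossel.
Gaussian bounds for noise correlation of functions.
\emph{Geom. Funct. Anal.}, 19(6), 2010. arXiv:math/0703683.

\bibitem[Ope26]{Ope26}
OpenAI.
The Unique Games Theorem.
Preprint, \texttt{github.com/openai/math}, September 2026.

\bibitem[Owe56]{Owe56}
D.~B. Owen.
Tables for computing bivariate normal probabilities.
\emph{Ann. Math. Statist.}, 27(4), 1956.

\bibitem[Rag08]{Rag08}
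P.~Raghavendra.
Optimal algorithms and inapproximability results for every CSP?
In \emph{STOC}, 2008.

\bibitem[RT12]{RT12}
P.~Raghavendra and N.~Tan.
Approximating CSPs with global cardinality constraints using SDP hierarchies.
In \emph{SODA}, 2012. arXiv:1110.1064.

\bibitem[Ye01]{Ye01}
Y.~Ye.
A .699-approximation algorithm for Max-Bisection.
\emph{Math. Program.}, 90(1), 2001.

\end{thebibliography}

\appendix
\section{Proofs of the Gaussian Facts}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:owen}]
We have $\Cut_{\trho}(t,t)=2\Phi(t)-2\Pr[X\le t,\ X'\le t]$, which vanishes at
$\trho=1$. The derivative of $\Pr[X\le t,\ X'\le t]$ with respect to the
correlation is the bivariate normal density at $(t,t)$. Hence
\[
\Cut_{\trho}(t,t)=\frac1\pi\int_{\trho}^1\frac{e^{-t^2/(1+s)}}{\sqrt{1-s^2}}\,ds.
\]
Now substitute $s=(1-x^2)/(1+x^2)$. Then $1+s=2/(1+x^2)$ and
$ds/\sqrt{1-s^2}=-2\,dx/(1+x^2)$, which gives the stated formula.
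\end{proof}

\begin{proof}[Derivation of Theorem~\ref{thm:mossel}]
The two bits of an admissible configuration have a joint distribution of full
support, and their maximal correlation is $|\trho|<1$. In this setting, Theorem
1.14 of~\cite{Mos10} includes the following statement. For every $\epsilon>0$
there is a $\delta_0>0$ such that, if $F,F'$ take values in $[0,1]$, have means
$\Phi(t),\Phi(t')$, and have all influences at most $\delta_0$, then
\[
\E F(x)F'(x')\ge\Pr[X\le t,\ X'\le t']-\epsilon.
\]
Here $X,X'$ are standard normal with correlation $-|\trho|$, which equals
$\trho$ by admissibility. Take $F=(1+f)/2$ and $F'=(1+f')/2$. Since
$(1-ff')/2=F+F'-2FF'$, this proves the theorem, with error $2\epsilon$, when the
ordinary influences of $f$ and $f'$ are at most $\delta_0$.

To pass to low-degree influences, apply to both functions the noise operator
that multiplies $\hat f(S)$ by $(1-\gamma)^{|S|}$. It preserves the range
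$[-1,1]$ and the means, and afterwards every influence is at most
$\delta+(1-\gamma)^{2d}$. By Cauchy--Schwarz, the quantity
$\E f(x)f'(x')=\sum_S\trho^{|S|}\hat f(S)\widehat{f'}(S)$ changes by at most
$\max_{n\ge0}2\gamma n|\trho|^n$. Take $\epsilon=\zeta/4$, and choose $\gamma$
so that this change is at most $\zeta$. Then choose $d$ and $\delta$ so that
$\delta+(1-\gamma)^{2d}\le\delta_0$.
\end{proof}

\end{document}
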